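\documentclass{amsart}
\usepackage{amssymb,amsmath}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Max}{Max}
\def\bar{\overline}

\numberwithin{equation}{section}

\begin{document}
\title{On stable convexity at CR singular points}
\author{Claude}
\date{Autonomous unpublished manuscript}

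\begin{abstract}
We consider smooth real submanifolds of dimension $m<n$ in complex $n$-manifolds, with CR singularities of arbitrary order. We prove that, outside a set of Taylor series of infinite codimension, every germ of such a submanifold is polynomially convex and stays so under all small smooth perturbations. It follows that a generic compact submanifold has a basis of Stein tubular neighborhoods. We also prove that in a Stein manifold the holomorphically convex embeddings contain an open and dense set, which has the weak homotopy type of the space of all embeddings.
\end{abstract}
\maketitle

\section{Introduction}
Let $f\colon Y\to X$ be a smooth embedding of a real $m$-manifold without boundary into a complex manifold $(X,J)$ of complex dimension $n$. In all our results $1\le m<n$. A point $p\in Y$ is \emph{totally real} if $T_pY\cap JT_pY=0$, and \emph{CR singular of order $s$} if this space has complex dimension $s>0$. For a generic embedding the points of order $s$ form a submanifold of codimension $2s(n-m+s)$. In high dimensions one therefore meets singular points of large order, for which no normal forms are available.

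The \emph{$\cO(X)$-hull} of a compact set $Z\subset X$ consists of the points $z$ such that $|h(z)|\le\max_Z|h|$ for all holomorphic functions $h$ on $X$. We call $Z$ \emph{$\cO(X)$-convex}, or \emph{polynomially convex} if $X=\C^n$, when it equals its hull.

Totally real submanifolds have all the convexity one can ask for. They are locally polynomially convex and have Stein tubular neighborhoods. Compact ones of dimension $m<n$ in $\C^n$ become polynomially convex after a small perturbation, and then remain so under further small perturbations, by the work of Forstneri\v c and Rosay \cite{FR}, Forstneri\v c \cite{Fo}, and L\o w and Wold \cite{LW}. Much less is known at CR singular points. Surfaces in $\C^2$ have a nontrivial local hull at elliptic points \cite{Bi} and are locally polynomially convex at hyperbolic points \cite{FSt}. Slapar found Stein tubular neighborhoods of surfaces with flat hyperbolic points \cite{S1}. In \cite{S2} he deformed the complex points of any codimension $2$ submanifold to two quadratic models, and so obtained $2$-strictly pseudoconvex tubular neighborhoods after an isotopy. For $m<n$, Coffman \cite{Co} gave a normal form for real analytic nondegenerate points of order one, and Gupta and Shafikov \cite{GS1} showed that it is locally polynomially convex; see also \cite{Al}. In response to a question of Izzo and Stout \cite{IS}, polynomially convex embeddings were constructed by Gupta and Shafikov \cite{GS2} for $n\ge\lfloor 5m/4\rfloor$, and by Arosio, Samuelsson Kalm and Wold \cite{ASW} for $n=m+1\le 12$ and for $n=\lfloor 5m/4\rfloor-1$, $m\ge12$. These constructions involve only points of order one, and they produce particular embeddings by successive perturbations. We ask instead whether a \emph{given} submanifold is convex near a singular point, and whether convexity survives \emph{every} small perturbation.

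In Section \ref{sec:tame} we define, for each $r$, a real algebraic set of codimension at least $r$ in a space of Taylor polynomials. A point is \emph{tame} if, in some local coordinates, the Taylor series of $f$ at that point avoids one of these sets. Thus the Taylor series which are not tame form a set of infinite codimension. An embedding is tame if all its points are. For compact $Y$ the tame embeddings are open and dense in $\cC^\infty(Y,X)$.

\begin{theorem}\label{thm1}
Let $p$ be a tame point of a smooth embedding $f\colon Y\to\C^n$. There are a compact neighborhood $K$ of $p$ and an integer $k$ such that, for every smooth $g$ sufficiently $\cC^k$ close to $f$, the set $g(K)$ is polynomially convex and the holomorphic polynomials are dense in $\cC(g(K))$. Every smooth embedding with the same $k$-jet at $p$ as $f$ is locally polynomially convex at $p$.
\end{theorem}

\begin{remark}
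There is no restriction on the order of the singular point or on its quadratic part, and no analyticity is assumed. Indeed, every finite jet is the jet of a tame series.
\end{remark}

A neighborhood of a submanifold is \emph{tubular} if it is diffeomorphic to the normal bundle, with the submanifold corresponding to the zero section. The next theorem is a counterpart for $m<n$ of the neighborhood theorem of \cite{S2}. It needs no isotopy.

\begin{theorem}\label{thm2}
Let $f\colon Y\to X$ be a tame embedding of a compact manifold into any complex manifold. Then $f(Y)$ has a basis of Stein tubular neighborhoods. It also has a Stein neighborhood $\Omega$ such that $f(Y)$ is $\cO(\Omega)$-convex and $\cO(\Omega)$ is dense in $\cC(f(Y))$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $Y$ be compact, let $X$ be Stein, and let $\cG\subset\cC^\infty(Y,X)$ be the set of tame embeddings with $\cO(X)$-convex image.
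\begin{itemize}
\item[i)] $\cG$ is open. Moreover, for each $f\in\cG$ there are $a,C>0$ such that, for all $g$ near $f$ and all small $\eta\ge0$, the $\cO(X)$-hull of the closed $\eta$-neighborhood of $g(Y)$ lies within distance $C\eta^a$ of $g(Y)$.
\item[ii)] Every smooth family of embeddings, parametrized by a compact manifold with or without boundary, can be $\cC^\infty$ approximated by families in $\cG$.
\end{itemize}
Hence $\cG$ is open and dense, and its inclusion into the space of all embeddings is a weak homotopy equivalence.
\end{theorem}

The main assertions are those on stability. Part ii) shows that stable convexity is the typical behavior for all $m<n$.

The proofs rest on a gap principle, Proposition \ref{gap}, which says that near a tame embedding there are no small nontrivial hulls. A sequence of shrinking hulls carries Jensen measures which concentrate exponentially fast. In the limit these measures see only Taylor series, and the series converge over a suitable non-archimedean field. The limit forces many coincidences among the fibers of the complexified embedding and its conjugate, and tameness rules them out.

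\section{On chains and tame points}\label{sec:tame}

For a power series $F$ we denote by $\bar F$ the series with conjugate coefficients. If $F$ is the Taylor series of a real analytic embedding, the fibers of $F$ and $\bar F$ define two equivalence relations on the complexification. For surfaces in $\C^2$ they give the involutions of Moser and Webster \cite{MW}. We use the same relations. When $m<n$, one cannot in general alternate between them for long.

Let $F,G$ be two maps defined on a set $B$. A \emph{chain} is a sequence $x_0,\ldots,x_{m+1}$ in $B$ with $x_j\ne x_{j+1}$, such that $F(x_j)=F(x_{j+1})$ for even $j$ and $G(x_j)=G(x_{j+1})$ for odd $j$. A \emph{configuration} consists of distinct points $x_1,\ldots,x_v\in B$ and two forests on $\{1,\ldots,v\}$, such that $F(x_i)=F(x_j)$ along the edges of the first and $G(x_i)=G(x_j)$ along the edges of the second. The pair of forests is its \emph{type}. If there are $e$ edges in total, the number $ne-mv$ is its \emph{excess}. An \emph{$r$-configuration}, $r\ge1$, has excess at least $r$ and at most $v_r=r(m+2)+n$ points.

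\begin{lemma}\label{chains}
If $(F,G)$ has $r$ pairwise disjoint chains, or if $F$ has an infinite fiber, then $(F,G)$ has an $r$-configuration.
\end{lemma}
\begin{proof}
A chain of distinct points has excess $n(m+1)-m(m+2)\ge1$. In any other chain, let $x_j=x_i$, $i<j$, be the first repetition. Then $j-i\ge2$, and the steps from $x_i$ to $x_j$ form a cycle containing both kinds of edges. The edges of each kind form a forest, and the excess is $(n-m)(j-i)\ge1$. Excess is additive in disjoint unions, which settles the first case. In the second case, $r+n$ points of a fiber, joined by a path, have excess at least $r$.
\end{proof}

Let $J_r$ be the space of polynomial maps $\C^m\to\C^n$ of degree less than $v_r$ in each variable, and let $F^{[r]}$ be the corresponding truncation of a series $F$. For each of the finitely many types $\theta$ of $r$-configurations, let
\[\cZ_\theta\subset(\C^m)^v\times J_r\times J_r\]
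be the set of $(x_1,\ldots,x_v,F,G)$ which form a configuration of that type. Elements of $J_r$ take arbitrary values at $v\le v_r$ distinct points, so the edges of the forests impose $ne$ independent linear conditions. Hence $\dim\cZ_\theta\le2\dim J_r-r$. Put
\[\Sigma_r=\{(F,G);\ (0,\ldots,0,F,G)\text{ lies in the closure of some }\cZ_\theta\}.\]
This is an algebraic subset of $J_r\times J_r$ of codimension at least $r$, invariant under the addition of constants. The pairs $(F,\bar F)$ make up a real form of $J_r\times J_r$. Therefore
\[\Sigma_r^\R=\{F\in J_r;\ (F,\bar F)\in\Sigma_r\}\]
is real algebraic of real codimension at least $r$.

A series $F\in\C[[x]]^n$, in $m$ variables, is \emph{tame} if $F^{[r]}\notin\Sigma_r^\R$ for some $r$. A point $p$ is \emph{tame} for $f$ if the Taylor series of $f$ is tame in some smooth coordinates centered at $p$ and some holomorphic coordinates centered at $f(p)$. This condition is open in $(p,f)$. Totally real points are tame, because maps near a holomorphic immersion are injective on a fixed neighborhood of $0$. Consider a family of embeddings of a compact $Y$, parametrized by a compact manifold $Q$. The jet transversality theorem, applied in finitely many charts with $r>m+\dim Q$, shows that all its members are tame after a small perturbation.

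Let now $\F$ be a field which is complete for a nontrivial non-archimedean absolute value $\|\cdot\|$, and which contains $\C$ as a trivially valued subfield. We write $\F^\circ=\{\|a\|\le1\}$ and $B=\{x\in\F^m;\ \|x\|<1\}$, using the maximum norm. Series in $\F^\circ[[x]]$ converge on $B$.

\begin{lemma}\label{special}
Let $P$ be a complex polynomial which vanishes on $\Sigma_r$.
\begin{itemize}
\item[i)] If $F,G\in\F^\circ[[x]]^n$ and $\|P(F^{[r]},G^{[r]})\|=1$, then $(F,G)$ has no $r$-configuration in $B$.
\item[ii)] If $\kappa\supset\C$ is an algebraically closed field, $F,G\in\kappa[[x]]^n$, $F(0)=0$ and $P(F^{[r]},G^{[r]})\ne0$, then the ideal $(F_1,\ldots,F_n)$ contains a power of the maximal ideal of $\kappa[[x]]$.
\end{itemize}
\end{lemma}
\begin{proof}
i) Suppose that $a_1,\ldots,a_v\in B$ form an $r$-configuration of type $\theta$, and choose $\rho<1$ with all $\|a_j\|\le\rho$. Put $q_i(t)=t^{v_r-v}\prod_j(t-a_{j,i})$ for $1\le i\le m$. In the remainder of $t^l$ modulo $q_i$, the coefficient of $t^h$ is a homogeneous integer polynomial of degree $l-h$ in the roots. Its absolute value is thus at most $\rho^{l-h}$. Replace every power $x_i^l$ in $F$ and $G$ by its remainder. The resulting series converge to polynomial maps $\widetilde F,\widetilde G$ of degree less than $v_r$ in each variable. These agree with $F,G$ at the points $a_j$, and their coefficients differ from those of $F^{[r]},G^{[r]}$ by at most $\rho$. In particular $\|P(\widetilde F,\widetilde G)\|=1$.

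The point $(a_1,\ldots,a_v,\widetilde F,\widetilde G)$ satisfies the equations and inequations which define $\cZ_\theta$. By the Nullstellensatz it is a zero of the ideal of $\cZ_\theta$. Again by the Nullstellensatz, a power of $P$ belongs to the sum of this ideal and the ideal generated by the coordinates of $(\C^m)^v$. This gives $\|P(\widetilde F,\widetilde G)\|<1$, a contradiction.

ii) Otherwise the ideal lies in a prime ideal with one dimensional quotient. Normalizing the quotient, we get a nonzero curve $\gamma\in(t\kappa[[t]])^m$ with $F(\gamma)=0$. The points $\gamma(\lambda t)$, $\lambda\in\C$, show that $F$ has an infinite fiber over $\F=\kappa((t))$. This contradicts i) and Lemma \ref{chains}.
\end{proof}

\section{States and conductors}

In this section $\F$ is in addition algebraically closed, its absolute value takes all positive real values, and it has an isometric involution $a\mapsto\bar a$ extending complex conjugation. Let $R$ be a commutative algebra with a conjugate linear involution, either over $\F$ or over $\C$ with its usual absolute value. A \emph{state} on $R$ is a linear functional $L$ with
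\[L(1)=1,\qquad L(\bar u)=\bar{L(u)},\qquad \|L(uv)\|^2\le\|L(u\bar u)\|\,\|L(v\bar v)\|.\]
Its \emph{null ideal} is
\[I=\{u;\ L(u\bar u)=0\}=\{u;\ L(uv)=0\text{ for all }v\}.\]
The involution and $L$ descend to $R/I$. This algebra is reduced: if $u^2\in I$, then $L((u\bar u)^2)=0$, so $u\bar u\in I$ and $L(u\bar u)=0$.

The first lemma is a version of the classical fact that a real function in a uniform algebra is constant on the support of a representing measure.

\begin{lemma}\label{conductor}
Suppose that $L$ is multiplicative on a unital subalgebra $A\subset R/I$, and that $c\cdot(R/I)\subset A$ for some nonzero $c\in R/I$. Then $R/I$ consists of constants, so $L$ is multiplicative on $R$.
\end{lemma}
\begin{proof}
The element $h=c\bar c$ is real and lies in $A$, so $L((h-L(h))^2)=0$. Thus $h=L(h)\ne0$. It follows that $c$ is invertible and $A=R/I$. If now $L(u)=0$, then $L(u\bar u)=L(u)L(\bar u)=0$, and $u=0$.
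\end{proof}

The \emph{conductor} of a ring extension $A\subset S$ is $\{c\in A;\ cS\subset A\}$.

\begin{lemma}\label{partner}
Let $A\subset S$ be a finite extension of reduced $\C$-algebras with zero conductor. Let $\phi\colon S\to\bL$ be a homomorphism to an algebraically closed field, such that $\fq=A\cap\ker\phi$ is a minimal prime of $A$. Then some homomorphism $\phi'\colon S\to\bL$, $\phi'\ne\phi$, agrees with $\phi$ on $A$.
\end{lemma}
\begin{proof}
The localization $A_\fq$ is a field of characteristic zero, and $S_\fq$ is a finite reduced algebra over it. So the number of extensions of $\phi|_A$ to $S$ equals the dimension of $S_\fq$ over $A_\fq$. If it were one, an element of $A\setminus\fq$ would annihilate the finitely generated module $S/A$.
\end{proof}

For $0<s<1$ let $T_s$ be the Tate algebra of series $\sum c_\alpha x^\alpha$ over $\F$ with $\|c_\alpha\|s^{|\alpha|}\to0$, normed by the maximum of these numbers. Its involution conjugates the coefficients. We have $\F^\circ[[x]]\subset T_t\subset T_s$ for $s<t<1$. Quotients of Tate algebras, in any number of variables, are called affinoid. We use the following standard facts \cite[Chapters 5 and 6]{BGR}.
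\begin{itemize}
\item Affinoid algebras are Noetherian Jacobson rings. Their ideals are closed, their maximal ideals have residue field $\F$, and $\dim T_s=m$.
\item A finite algebra over an affinoid algebra is affinoid. All $\F$-algebra homomorphisms between affinoid algebras are continuous.
\item If $u_1,\ldots,u_m$ in an affinoid algebra $\Lambda$ are bounded by $t$ on the set $\Max\Lambda$ of maximal ideals, then $x_i\mapsto u_i$ defines a homomorphism $T_t\to\Lambda$.
\end{itemize}
If a homomorphism $\Lambda_1\to\Lambda_2$ of affinoid algebras induces a map $\Max\Lambda_2\to\Max\Lambda_1$ with finite fibers, then $\dim\Lambda_2\le\dim\Lambda_1$. This follows from the fiber dimension inequality for Noetherian local rings.

\begin{proposition}\label{rigid}
Let $F\in\F^\circ[[x]]^n$ and $F(0)=0$. Assume that $\|P(F^{[r]},\bar F^{[r]})\|=1$ for a complex polynomial $P$ vanishing on $\Sigma_r$, and that the linear part of $(F,\bar F)$ has an $m\times m$ minor of absolute value one. If a continuous state $L$ on $T_{s_0}$, $0<s_0<1$, is multiplicative on $\F[F_1,\ldots,F_n]$, then it is multiplicative on $T_{s_0}$.
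\end{proposition}
\begin{proof}
We assume that $L$ is not multiplicative and construct infinitely many disjoint chains for $(F,\bar F)$ in $B$. This will contradict Lemmas \ref{chains} and \ref{special}.

\emph{Step 1: the coordinates are integral over $F$.} Apply Lemma \ref{special} ii) over the residue field of $\F$. Lifting the resulting relations, we find an integer $l$ and $\varpi\in\F$, $0<\|\varpi\|<1$, such that
\[(x)^l\subset(\varpi,F)+(x)^{l+1}\quad\text{in }\F^\circ[[x]].\]
Since $1+(x)$ consists of units, Nakayama's lemma gives $(x)^l\subset(\varpi,F)$. So every $u\in\F^\circ[[x]]$ is a polynomial of degree less than $l$ plus an element $\varpi u_0+\sum F_ju_j$. Repeating this for the $u_j$, and so on, we obtain $u=\sum_{|\alpha|<l}Q_\alpha(F)x^\alpha$ with $Q_\alpha\in\F^\circ[[y_1,\ldots,y_n]]$; the process converges coefficientwise. Thus $\F^\circ[[x]]$ is a finite $\F^\circ[[y]]$-module. The determinant trick, applied to multiplication by $x_i^l$, gives equations
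\begin{equation}\label{integral}
x_i^{lN}+a_{i1}(F)x_i^{l(N-1)}+\cdots+a_{iN}(F)=0,\qquad a_{ij}\in(\varpi,y)\F^\circ[[y]].
\end{equation}

\emph{Step 2: finite extensions with zero conductor.} Let $I$ be the null ideal of $L$, and put $R_s=T_s/(I\cap T_s)$ for $s_0\le s<1$. These are reduced affinoid algebras, and $R_t\subset R_s$ for $t>s$. The $F_j$ have norm at most $s$ in $T_s$. So $y\mapsto F$ maps the Tate algebra of radius $s$ in the variables $y$ to $R_s$. Let $A_s$ be its image, and let
\[S_s=A_s[x_1,\ldots,x_m]\subset R_s.\]
By (\ref{integral}), $S_s$ is finite over $A_s$, hence affinoid. It is dense in $R_s$, and $L$ is multiplicative on the closure of $A_s$. An element of the conductor of $A_s\subset S_s$ multiplies $R_s$ into this closure. By Lemma \ref{conductor} and the density of $T_s$ in $T_{s_0}$, the conductor is zero.

On $\Max S_s$, equation (\ref{integral}) bounds $\|x_i\|$ by $\max(s,\|\varpi\|)^{1/(lN)}<1$. For $t$ close to $1$ we therefore have a homomorphism $T_t\to S_s$ with $x\mapsto x$. By continuity, its composition with $S_s\subset R_s$ is the natural map. Hence
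\begin{equation}\label{sandwich}
R_t\subset S_s\subset R_s\qquad\text{for all $t$ close to $1$.}
\end{equation}
The same statements hold for the conjugate algebras $\bar A_s\subset\bar S_s$, which are built from $\bar F$.

\emph{Step 3: extending a family.} By a \emph{family} we mean a homomorphism $\phi\colon R_s\to\Lambda$, for some $s$, to an affinoid integral domain, such that the map $\phi(x)\colon\Max\Lambda\to B$ has finite fibers. Its dimension is $\dim\Lambda\le m$. Let $d$ be the largest dimension of a family.

A point of $\Max S_s$ is determined by the values of $x$ and $F$, and so, by (\ref{sandwich}), by the values of $x$ alone. Thus $R_t\to S_s/\mathfrak p$ is a family for every prime $\mathfrak p$, and
\[\dim A_s=\dim S_s\le d.\]
Let $\phi\colon R_s\to\Lambda$ be a family of dimension $d$, and let $\fq=A_s\cap\ker\phi$. Both maps $\Max\Lambda\to\Max S_s\to\Max A_s$ have finite fibers. Hence $\dim A_s/\fq\ge d$, and $\fq$ is minimal. Lemma \ref{partner} gives a homomorphism $\phi'$ from $S_s$ to an algebraic closure of the fraction field of $\Lambda$, which agrees with $\phi$ on $A_s$ and satisfies
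\[\phi'(x)\ne\phi(x),\qquad\phi'(F)=\phi(F).\]
It takes values in the domain $\Lambda'=\Lambda[\phi'(x)]$, which is finite over $\Lambda$. The map $\phi(F)$ has finite fibers on $\Max\Lambda'$, and it factors through $\phi'(x)$. So $\phi'|_{R_t}$ and $\phi$ are both $d$-dimensional families with values in $\Lambda'$. The same construction works with $\bar F$ in place of $F$.

\emph{Step 4: chains.} Suppose that $d=0$. Then for $t$ close to $1$ the algebra $R_t$ is a finite product of copies of $\F$. The involution permutes its minimal idempotents $e$. Since $L(e\bar e)\ne0$, it fixes each of them. So the points of $\Max R_t\subset B$ are fixed by conjugation. Step 3 gives two different such points with the same value of $F$, hence also of $\bar F$. But $(F,\bar F)$ is injective on $B$. Indeed, its linear part is an isometry, and the values of the remaining terms at $x\ne x'$ differ by less than $\|x-x'\|$. Thus $d\ge1$.

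Apply Step 3 alternately with $F$ and $\bar F$. We get families $\phi_0,\ldots,\phi_{m+1}$ with values in one $d$-dimensional domain $\Lambda$. For each $j$ choose a nonzero component of $\phi_j(x)-\phi_{j+1}(x)$, and let $h\ne0$ be their product. At every point of $\Max\Lambda$ where $h$ does not vanish, the values of $\phi_0(x),\ldots,\phi_{m+1}(x)$ form a chain. There are infinitely many such points, since $\Lambda$ is a Jacobson domain and not a field. The maps $\phi_j(x)$ have finite fibers, so infinitely many of these chains are pairwise disjoint.
\end{proof}

\section{Jensen measures}

Fix a Hermitian metric on $X$ and a proper smooth embedding of $X$ into a Euclidean space. We write $|\zeta-z|$ for the Euclidean distance and $\cL$ for the Levi form. Fix also a compact set $D_0\subset X$ and a smooth strictly plurisubharmonic function $\tau$ near $D_0$.

For a compact set $D\subset D_0$ let $\cP(D)$ be the cone of smooth plurisubharmonic functions defined near $D$. For a nonempty compact set $Z\subset D$ put
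\[\widehat Z_D=\{z\in D;\ \varphi(z)\le\max\nolimits_Z\varphi\text{ for all }\varphi\in\cP(D)\}.\]
If $X$ is Stein and $D$ is $\cO(X)$-convex, this is the $\cO(X)$-hull of $Z$; see \cite[Section 1.3]{St2}. A \emph{Jensen pair} $(z,\mu)$ consists of $z\in D$ and a probability measure $\mu$ on $Z$ with $\varphi(z)\le\int\varphi\,d\mu$ for all $\varphi\in\cP(D)$. Then $z\in\widehat Z_D$. We measure the size of the hull by the number $\sigma_D(Z)\ge0$ defined by
\[\sigma_D(Z)^2=\sup\Big\{\int\tau\,d\mu-\tau(z);\ (z,\mu)\text{ is a Jensen pair}\Big\}.\]
Weak limits of Jensen pairs are Jensen pairs. So $\sigma_D$ is upper semicontinuous: if $\sigma_D(Z)<s$, the same is true for all compact subsets of $D$ in a small neighborhood of $Z$.

The next lemma combines Edwards' duality argument with bounded functions of large Levi form, as in the theory of B-regular sets \cite{Si}.

\begin{lemma}\label{decay}
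Every point of $\widehat Z_D$ belongs to a Jensen pair. There are $c,C>0$, independent of $D$ and $Z$, with the following property. If $0<s\le1$ and $\sigma_D(Z)\le s$, then every Jensen pair $(z,\mu)$ and every smooth function $u$ on $X$ satisfy
\begin{equation}\label{estimate}
\Big|\int u\,d\mu-u(z)\Big|\le Cs^2\sup_{\zeta\in D_0}|\del\bar\del u(\zeta)|\,e^{-c|\zeta-z|/s}.
\end{equation}
If $\sigma_D(Z)\le1$, then $\widehat Z_D$ lies within distance $C\sigma_D(Z)$ of $Z$.
\end{lemma}
\begin{proof}
For $z\in\widehat Z_D$ and real $h\in\cC(Z)$ let
\[q(h)=\inf\{-\varphi(z);\ \varphi\in\cP(D),\ \varphi+h\le0\text{ on }Z\}.\]
This functional is sublinear, and $\min h\le q(h)\le\max h$. The Hahn--Banach theorem gives a linear functional $\mu\le q$ with $\mu(\tau)=q(\tau)$. Then $(z,\mu)$ is a Jensen pair, and $q(\tau)\le\tau(z)+s^2$. So there is $\varphi\in\cP(D)$ with $(\varphi+\tau)(z)>-2s^2$ and $\varphi+\tau\le0$ on $Z$. The last inequality also holds on $\widehat Z_D$. A regularized maximum of finitely many such functions gives $\varphi\in\cP(D)$ for which $\lambda=(\varphi+\tau)/s^2$ satisfies
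\[|\lambda|<3,\qquad\cL\lambda\ge c_0s^{-2}\qquad\text{near }\widehat Z_D.\]
Here $c_0>0$ depends only on $\tau$ and $D_0$.

Now fix a Jensen pair $(z,\mu)$ and put
\[E=\tfrac12e^{\lambda-3},\qquad b=(1+|\zeta-z|^2/s^2)^{1/2},\qquad\psi=E-cb.\]
We have $|\del b|\le C_1/s$ and $|\cL b|\le C_1/s^2$. Near $\widehat Z_D$ we also have $e^{-6}/2<E<1/2$ and $\cL E=E(\cL\lambda+|\del\lambda|^2)$. Hence
\[\cL\psi-|\del\psi|^2\ge\big(\tfrac12e^{-6}c_0-cC_1-2c^2C_1^2\big)s^{-2}.\]
Fix $c>0$ so small that the bracket is positive. Then $w=e^{-\psi}$ satisfies $w(z)\le e^c$ and
\[\cL(-w)\ge c_1s^{-2}e^{c|\zeta-z|/s}\qquad\text{near }\widehat Z_D,\]
with a fixed $c_1>0$.

Jensen's inequality holds for every smooth function $h$ which is plurisubharmonic only near $\widehat Z_D$. To see this, cut $h$ off outside a neighborhood $U$ of $\widehat Z_D$. By compactness there is a strictly plurisubharmonic $\varphi_1\in\cP(D)$, negative on $\widehat Z_D$ and positive on $D\setminus U$. Adding a suitable convex increasing function of $\varphi_1$, which vanishes on $\widehat Z_D$, we get an element of $\cP(D)$ equal to $h$ on $\widehat Z_D$.

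We may assume that $u$ is real. If $A$ exceeds $s^2/c_1$ times the supremum in (\ref{estimate}), both functions $\pm u-Aw$ are plurisubharmonic near $\widehat Z_D$. Since $w>0$, Jensen's inequality gives $|\int u\,d\mu-u(z)|\le Aw(z)$. This proves (\ref{estimate}). For the last statement take $u=|\zeta-z|^2$ and let $s$ decrease to $\sigma_D(Z)$.
\end{proof}

\begin{proposition}\label{gap}
Let $K\subset Y$ be a compact set of tame points of an embedding $f\colon Y\to X$. There are $\sigma_0>0$, $0<a\le1$ and a $\cC^\infty$ neighborhood $\cU$ of $f$ with the following property. If $g\in\cU$, $\eta\ge0$, and $Z\subset D\subset D_0$ are compact sets such that $Z$ lies within distance $\eta$ of $g(K)$, then
\[\sigma_D(Z)\ge\sigma_0\qquad\text{or}\qquad\sigma_D(Z)\le\eta^a.\]
\end{proposition}
\begin{proof}
Suppose not. Then there are $g_\nu\to f$ and $Z_\nu\subset D_\nu\subset D_0$ such that $\sigma_\nu=\sigma_{D_\nu}(Z_\nu)\in(0,1)$ tends to zero and $Z_\nu$ lies within distance $\sigma_\nu^\nu$ of $g_\nu(K)$. Choose Jensen pairs with
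\begin{equation}\label{large}
\int\tau\,d\mu_\nu-\tau(z_\nu)\ge\sigma_\nu^2/2.
\end{equation}
By Lemma \ref{decay} there are $p_\nu\in K$ with $|g_\nu(p_\nu)-z_\nu|=O(\sigma_\nu)$. We may assume that $p_\nu\to p$. From now on we use coordinates at $p$ and $f(p)$ in which the Taylor series of $f$ is tame, and we put $w_\nu=g_\nu(p_\nu)$.

Call a sequence \emph{negligible} if it is $O(\sigma_\nu^l)$ for every $l$. Let
\[E_\nu=\{\zeta\in Z_\nu;\ |\zeta-z_\nu|\le\sigma_\nu^{1/2}\}.\]
Apply (\ref{estimate}) to $\chi(|\zeta-z_\nu|^2/\sigma_\nu)$, where $\chi\ge0$ vanishes on $[0,1/4]$ and equals $1$ on $[1,\infty)$. It shows that $1-\mu_\nu(E_\nu)$ is negligible. Next apply (\ref{estimate}) to the monomial $(\zeta-w_\nu)^\beta$, multiplied by a fixed cutoff function equal to $1$ near $f(p)$. It shows that
\begin{equation}\label{moments}
\int_{E_\nu}(\zeta-w_\nu)^\beta d\mu_\nu-(z_\nu-w_\nu)^\beta\quad\text{is negligible for every }\beta.
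\end{equation}
For $\zeta\in E_\nu$ choose, measurably in $\zeta$, a point of $K$ whose image under $g_\nu$ is within $2\sigma_\nu^\nu$ of $\zeta$. For large $\nu$ the maps $g_\nu$ are uniformly bi-Lipschitz on $K$. So this point has the form $p_\nu+x_\nu(\zeta)$, where $x_\nu(\zeta)\in\R^m$ and $|x_\nu(\zeta)|\le C\sigma_\nu^{1/2}$.

We pass to the limit in Robinson's field of asymptotic numbers \cite{LR}. The same field is used for degenerating sequences of rational maps in \cite{Lu,FG}. Fix a nonprincipal ultrafilter $\omega$ on the positive integers. For a sequence $b=(b_\nu)$ of complex numbers put
\[\|b\|=\lim\nolimits_\omega|b_\nu|^{1/|\log\sigma_\nu|}.\]
The sequences with $\|b\|<\infty$, modulo those with $\|b\|=0$, form a complete and algebraically closed non-archimedean field $\F$; see \cite[Section 6]{Lu}. We write $[b_\nu]$ for the class of $b$. Negligible sequences give $0$, bounded ones give elements of $\F^\circ$, and sequences with a nonzero limit have absolute value one. Conjugation acts termwise, and $\|[\sigma_\nu^t]\|=e^{-t}$.

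Let $s_0=e^{-1/2}$ and define
\[L(x^\alpha)=\Big[\int_{E_\nu}x_\nu^\alpha\,d\mu_\nu\Big].\]
Since $\|L(x^\alpha)\|\le s_0^{|\alpha|}$, this extends to a continuous linear functional on $T_{s_0}$. It is a state. For polynomials the required inequality follows from the Cauchy--Schwarz inequality for $\mu_\nu$, and it extends by continuity.

Let $F\in\F^\circ[[x]]^n$ be the series whose coefficients are the classes of the Taylor coefficients of $g_\nu(p_\nu+x)-w_\nu$. These sequences converge to the Taylor coefficients of $f$ at $p$. As $f$ is an immersion and its Taylor series is tame, $F$ satisfies the assumptions of Proposition \ref{rigid}.

For $\zeta\in E_\nu$, the Taylor polynomial of degree $l$ of $g_\nu(p_\nu+x)-w_\nu$, evaluated at $x_\nu(\zeta)$, equals $\zeta-w_\nu$ up to $O(\sigma_\nu^{(l+1)/2})$. The terms of $F$ of degree greater than $l$ have norm at most $s_0^{l+1}$ in $T_{s_0}$. Letting $l\to\infty$, we obtain
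\begin{equation}\label{transfer}
L(F^\beta\bar F^\gamma)=\Big[\int_{E_\nu}(\zeta-w_\nu)^\beta\,\bar{(\zeta-w_\nu)}{}^{\,\gamma}\,d\mu_\nu\Big].
\end{equation}
By (\ref{moments}), $L(F^\beta)=b^\beta$ for $b=[z_\nu-w_\nu]$. So $L$ is multiplicative on polynomials in $F$, and by Proposition \ref{rigid} it is multiplicative on $T_{s_0}$. In particular $L((F_j-b_j)(\bar F_j-\bar b_j))=0$ for all $j$. By (\ref{transfer}), the sequence $\int|\zeta-z_\nu|^2d\mu_\nu$ is zero in $\F$. Since $\tau$ is Lipschitz, the left side of (\ref{large}) is then zero in $\F$ as well. But (\ref{large}) says that its absolute value is at least $e^{-2}$.
\end{proof}

\section{Proof of main theorems}

We begin with approximation. We use the following form of a theorem of O'Farrell, Preskenis and Walsh (\cite{OPW}, \cite[Section 6.3]{St2}). Let $E$ be polynomially convex and let $E_0\subset E$ be closed. If $E\setminus E_0$ is locally contained in totally real submanifolds, then every continuous function on $E$ which vanishes on $E_0$ is a uniform limit of polynomials.

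\begin{lemma}\label{approx}
Let $X$ be Stein, and let $K\subset Y$ be a compact set of tame points of $f$. If $f(K)$ is $\cO(X)$-convex, then $\cO(X)$ is dense in $\cC(f(K))$.
\end{lemma}
\begin{proof}
Embed $X$ properly and holomorphically in a complex Euclidean space, and identify $Y$ with $f(Y)$. Let $E$ be the closure of the union of the supports of all measures on $K$ which annihilate the polynomials. Continuous functions on $K$ vanishing on $E$ are limits of polynomials, so $E$ is polynomially convex. Suppose that $E$ is not empty.

Choose an open set $U\subset Y$ meeting $E$ and a submanifold $S\supset E\cap U$ of $U$, such that $j=\dim S$ is as small as possible. Suppose that a smooth real function on an open part of $S$ vanishes on $E$. By minimality its differential vanishes on $E$, and by induction it is flat there. If $S$ were totally real at no point of $E\cap U$, this would apply to the $j\times j$ minors of the complex Jacobian matrix of $f|_S$. The Taylor series $H(t)$ of $f|_S$ at a point of $E\cap U$ would then have a Jacobian matrix of rank less than $j$ over $\C[[t]]$.

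On the other hand, Lemma \ref{special} ii) shows that, in centered coordinates, the components of $H$ generate an ideal of finite codimension. So each $t_i$ satisfies an equation $Q(H(t),t_i)=0$, where $Q\in\C[[y]][T]$ is monic. After replacing $Q$ by a suitable derivative in $T$, we have in addition $Q_T(H(t),t_i)\ne0$. Differentiating the equation, we see that $dt_i$ is a combination of $dH_1,\ldots,dH_n$ over the fraction field of $\C[[t]]$. So the rank is $j$.

Hence we can shrink $U$ so that $S$ is totally real and $E\cap U$ is still nonempty. By the theorem quoted above, with $E_0=E\setminus U$, all annihilating measures vanish on $U$. This contradicts the definition of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $D=D_0$ be a closed ball centered at $f(p)$, and let $\tau=|\zeta|^2$. In a Jensen pair $(z,\mu)$ the point $z$ is the barycenter of $\mu$. Therefore $\int\tau\,d\mu-\tau(z)=\int|\zeta-z|^2d\mu$, and $\sigma_D(Z)$ is at most the diameter of $Z$. Apply Proposition \ref{gap} to a compact neighborhood of $p$ consisting of tame points. Choose a smaller neighborhood $K$ such that $f(K)$ lies in the interior of $D$ and has diameter less than $\sigma_0$. For $g$ near $f$ the proposition, with $\eta=0$, gives $\sigma_D(g(K))=0$. By Lemma \ref{decay}, $g(K)$ is polynomially convex. Tameness is an open condition, so Lemma \ref{approx} gives the approximation.

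Every $\cC^\infty$ neighborhood of $f$ contains a $\cC^k$ neighborhood for some $k$. Suppose that $g$ and $f$ have the same $k$-jet at $p=0$, and let $\chi$ be a cutoff function equal to $1$ near $0$. The maps $f+\chi(x/\varepsilon)(g-f)$ agree with $g$ near $p$ and tend to $f$ in $\cC^k$ as $\varepsilon\to0$. This proves the last statement.
\end{proof}

For Theorem \ref{thm2} we need to remove superfluous topology from a Stein neighborhood. Related handle arguments appear in \cite{CE2}. We use two known theorems.
\begin{itemize}
\item (Wall \cite{Wa}) Let $M$ be a compact connected cobordism such that $(M,\del_-M)$ is $r$-connected, where $r\le\dim M-4$. Then $M$ is built on $\del_-M$ with handles of index greater than $r$.
\item (Eliashberg \cite{El}; see \cite[Chapter 8]{CE1} and \cite{FSl}) Let $U$ be a complex manifold of dimension $n\ge3$. Suppose it has a Morse exhaustion with all indices at most $n$, which is strictly plurisubharmonic near a regular sublevel set $W$. Then the identity of $U$ is isotopic, through open embeddings $U\to U$ fixed near any given compact subset of the interior of $W$, to an embedding with Stein image.
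\end{itemize}

\begin{lemma}\label{tubular}
Let $X$ be Stein. A compact $\cO(X)$-convex submanifold $Y\subset X$ of dimension $m<n$ has a basis of Stein tubular neighborhoods.
\end{lemma}
\begin{proof}
Curves are totally real, so we may assume that $n\ge3$. We may also assume that $Y$ is connected. Let $T$ be a small closed tubular neighborhood. There is a nonnegative plurisubharmonic exhaustion of $X$ with zero set $Y$. By perturbing it we get a strictly plurisubharmonic Morse exhaustion $\rho$, two of its regular sublevel sets $W,W_1$, and a thinner tube $T_1$, such that
\[Y\subset W\subset T_1\subset W_1\subset T,\]
each set lying in the interior of the next. Let $M$ be the closure of $T\setminus W$.

The pair $(T,\del T)$ is $n$-connected, because $Y$ has codimension greater than $n$. All indices of $\rho$ are at most $n$, so $T$ is obtained from $M$ by attaching handles of index at least $n\ge3$. Hence $\del T$, $M$ and $T$ are connected and have the same fundamental group $\pi$. We use homology and cohomology with local coefficients $\Z[\pi]$. The restriction $H^n(W_1)\to H^n(W)$ is onto, since $H^{n+1}(W_1,W)=0$. It factors through $H^n(T_1)=H^n(Y)=0$. Thus $H^j(W)=0$ for all $j\ge n$, and by excision and duality
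\[H_j(T,M)\cong H^{2n-j}(W)=0\qquad\text{for }j\le n.\]
The exact sequence of the triple gives $H_j(M,\del T)=0$ for $j\le n-1$. By the Hurewicz theorem $(M,\del T)$ is $(n-1)$-connected.

Since $n-1\le2n-4$, Wall's theorem shows that $M$ is built on $\del T$ with handles of index at least $n$. Dually, $T$ is built on $W$ with handles of index at most $n$. So $\rho$ extends from a neighborhood of $W$ to a Morse exhaustion of the interior of $T$ with indices at most $n$. Eliashberg's theorem gives a diffeomorphism of the interior of $T$ onto a Stein open subset of it, which is the identity near $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Identify $Y$ with $f(Y)$. By Theorem \ref{thm1} we can cover $Y$ by finitely many open sets $U_j$, relatively compact in coordinate charts, such that polynomials in the coordinates are dense in $\cC(Y\cap\bar U_j)$. Choose smooth functions $0\le\chi_j\le1$ with compact support in $U_j$, such that the interiors of the sets $\{\chi_j=1\}$ cover $Y$.

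Let $\varepsilon>0$ be small. Subtracting the real part of a polynomial from a multiple of $|z|^2$, we get functions $\lambda_j$ with $\cL\lambda_j\ge2$ and $|\lambda_j|<\varepsilon$ near $Y\cap\bar U_j$. The regularized maximum $\lambda^\varepsilon$ of the functions $\lambda_j+4\varepsilon\chi_j$ is smooth near $Y$. Indeed, near $\del U_j$ the $j$-th function is less than $\varepsilon$, while another one is greater than $3\varepsilon$. Near $Y$ we have
\[\cL\lambda^\varepsilon\ge1,\qquad|\lambda^\varepsilon|\le6\varepsilon.\]
Let $\tau$ be one of these functions, and let $D_0$ be a compact neighborhood of $Y$ near which it is strictly plurisubharmonic. Take $\sigma_0$ from Proposition \ref{gap}, with $K=Y$, and choose $A$ with $\cL\tau\le A$ near $D_0$. For every small $\varepsilon$ there is a compact neighborhood $D\subset D_0$ of $Y$ such that $A\lambda^\varepsilon-\tau\in\cP(D)$ and $|\lambda^\varepsilon|\le6\varepsilon$ on $D$. Then $\sigma_D(Y)^2\le12A\varepsilon$. For small $\varepsilon$ this is less than $\sigma_0^2$. Hence $\sigma_D(Y)=0$ and $\widehat Y_D=Y$.

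Consequently there is a strictly plurisubharmonic $\varphi\in\cP(D)$ which is negative on $Y$ and positive on $\del D$. The set $\Omega=\{z\in D;\ \varphi(z)<0\}$ is Stein. In it $Y$ is convex with respect to plurisubharmonic functions, and so $\cO(\Omega)$-convex. It remains to apply Lemmas \ref{approx} and \ref{tubular} in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
i) Let $f\in\cG$. Let $D=D_0$ be an $\cO(X)$-convex compact neighborhood of $f(Y)$, and let $\tau$ be strictly plurisubharmonic on $X$. By Lemma \ref{approx}, the only Jensen pairs of $f(Y)$ are $(z,\delta_z)$, so $\sigma_D(f(Y))=0$. Let $Z$ be the closed $\eta$-neighborhood of $g(Y)$. By upper semicontinuity, $\sigma_D(Z)<\sigma_0$ if $g$ is near $f$ and $\eta$ is small. Proposition \ref{gap} gives $\sigma_D(Z)\le\eta^a$, and Lemma \ref{decay} gives the stated estimate. The case $\eta=0$ and the openness of tameness show that $\cG$ is open.

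ii) Let $f_t$, $t\in Q$, be the family, with $Q$ embedded in $\R^j$. By Section \ref{sec:tame} we may assume that all $f_t$ are tame. This persists under small perturbations, so it is enough to make the images convex. They lie in a relatively compact Stein Runge domain $\Omega\subset X$, and it suffices to make them $\cO(\Omega)$-convex. By a theorem of Stout (\cite{St1}, see also \cite{DLS}), every relatively compact domain in a Stein manifold is biholomorphic to a domain in an affine algebraic manifold. So we may assume that $X\subset\C^N$ is algebraic, and aim at polynomial convexity.

We first write the submanifolds as preimages, following the method of Thom and Nash. Put $\ell=2n-m>n$. Consider pairs $(\Pi,w)$ of a real symmetric $2N\times2N$ matrix and a vector in $\R^{2N}$. Let $H$ be the set of pairs for which $\ell$ eigenvalues of $\Pi$ are greater than $1/2$, the others are less than $1/2$, and $w$ is orthogonal to the eigenvectors of the first group. This is a semialgebraic submanifold of codimension $\ell$. Its complex Zariski closure $H_\C$ also has codimension $\ell$.

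For $\zeta\in\R^{2N}$ near $f_t(Y)$, let $\xi$ be the nearest point of $f_t(Y)$. Put $\Psi_t(\zeta)=(\Pi,\zeta-\xi)$, where $\Pi$ is the orthogonal projection onto the normal space of $f_t(Y)$ in $X$ at $\xi$. The map $\Psi_t|_X$ sends $f_t(Y)$ into $H$ and is transverse to $H$ there. By the implicit function theorem, every family $\Psi'_t$ close to $\Psi_t$ gives a family of embeddings $g_t\colon Y\to X$ close to $f_t$, with $\Psi_t'(g_t(Y))\subset H$. We take
\[\Psi_t'=\Theta_t+q.\]
Here $\Theta$ is a real polynomial approximation of $\Psi$ in $(\zeta,t)$, and $q$ is a small real polynomial map on $\R^{2N}$ of degree at most $\delta$. We fix $r=j+1$ and $\delta>\max(\deg\Theta,v_r)$. Writing $\zeta'$ for $\bar\zeta$, we extend these polynomials to $\C^{2N}$ and put
\[V_t=\{(\zeta,\zeta')\in X\times\bar X;\ (\Theta_t+q)(\zeta,\zeta')\in H_\C\},\]
where $\bar X$ is the conjugate variety. We claim that for all $q$ outside a proper algebraic set, and for all $t$:
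\begin{itemize}
\item[a)] the pair of maps $(\zeta,\zeta')$ has no $r$-configuration in $V_t$;
\item[b)] the map $\zeta\colon V_t\to X$ is finite.
\end{itemize}
Real polynomials are Zariski dense among complex ones, so we may count complex parameters.

The configurations of a given type in $X\times\bar X$ form a set of dimension at most $2nv-ne$. The map $q$ takes arbitrary values at $v$ distinct points. So for a fixed configuration and a fixed $t\in\C^j$, the condition that all its points lie in $V_t$ has codimension at least $\ell v$. The maps $q$ which violate a) therefore lie in a set of codimension at least
\[\ell v-(2nv-ne)-j=ne-mv-j\ge1.\]

For b), let $H_\infty$ and $\bar X_\infty$ be the cones at infinity of $H_\C$ and $\bar X$, and let $q_\delta$ be the homogeneous part of $q$ of degree $\delta$. The cone $H_\infty$ has codimension $\ell>n=\dim\bar X_\infty$. So a general $q$ satisfies $q_\delta(0,\zeta')\notin H_\infty$ for all nonzero $\zeta'\in\bar X_\infty$. Suppose $V_t$ contained a sequence with $\zeta$ bounded and $\zeta'\to\infty$. Dividing $\Theta_t+q$ by $|\zeta'|^\delta$ and passing to a limit would contradict this condition. So the projection is a proper map of affine varieties, hence finite.

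Fix a small $q$ satisfying a) and b), and fix $t$. A point $z$ of the polynomial hull of $g_t(Y)$ has a representing probability measure $\mu$ on $g_t(Y)$. The formula $L(u)=\int u(\zeta,\bar\zeta)\,d\mu$ defines a state on $\C[\zeta,\zeta']$, with the involution exchanging $\zeta$ and $\zeta'$. Let $S$ be the quotient by the null ideal, and let $A\subset S$ be the image of $\C[\zeta]$. Then $L$ is multiplicative on $A$, and $S$ is a quotient of the coordinate ring of $V_t$. By b), $S$ is finite over $A$, and so also over $\bar A$.

Suppose that $\mu$ is not a point mass. By Lemma \ref{conductor}, both extensions have zero conductor. Moreover $d=\dim S\ge1$, since otherwise $\mu$ has finite support and $A=S$. Choose a homomorphism $\phi_0$ from $S$ to an algebraically closed field, whose image has dimension $d$. Then $\dim\phi_0(A)=d=\dim A$, so Lemma \ref{partner} applies. It gives $\phi_1\ne\phi_0$, equal to $\phi_0$ on $A$, whose image again has dimension $d$. Alternating between $A$ and $\bar A$, we get $\phi_0,\ldots,\phi_{m+1}$. The domain generated by their images is finite over each image. As in Step 4 of Proposition \ref{rigid}, its maximal ideals give infinitely many disjoint chains in $V_t$. This contradicts a) and Lemma \ref{chains}. Hence $\mu$ is a point mass and $z\in g_t(Y)$, which proves ii).

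Embeddings are dense in $\cC^\infty(Y,X)$ because $2m<2n$, so $\cG$ is dense. Finally, take a continuous map of a disc into the space of embeddings, with boundary in $\cG$. By smoothing and ii), it is homotopic to a map into $\cG$ by an arbitrarily small homotopy. By i), the boundary stays in $\cG$ during this homotopy. So the inclusion is a weak homotopy equivalence.
\end{proof}

\begin{remark}
The assumption $m<n$ cannot be relaxed. For $m=n\ge2$, elliptic points persist under perturbation and carry Bishop discs \cite{Bi}. Also, in contrast with the totally real case \cite{LW}, stability never holds in the $\cC^1$ topology at a CR singular point. Let $z$ be a coordinate on the complex tangent space, and let $w$ be a coordinate transverse to the complex span of the tangent space. A $\cC^1$ small change turns the submanifold locally into the graph $w=|z|^2$ over its tangent space, and this graph bounds small analytic discs. Since Proposition \ref{gap} is proved by contradiction, we obtain no explicit values for the order $k$ in Theorem \ref{thm1} or the exponent $a$ in Theorem \ref{thm3}.
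\end{remark}

\end{document}
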